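\documentclass[12pt,oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm,typearea}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Qbar}{\overline{\mathbb{Q}}}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\BH}{\mathbb{H}}
\newcommand{\BV}{\mathbb{V}}
\newcommand{\CS}{\mathcal{S}}
\newcommand{\CD}{\mathcal{D}}
\newcommand{\CY}{\mathcal{Y}}
\newcommand{\gr}{\mathrm{gr}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\hBB}{h_{\mathrm{BB}}}
\newcommand{\hW}{h_{\mathrm{Weil}}}
\newcommand{\amp}{\mathrm{amp}}
\newcommand{\Betti}{\mathrm{Betti}}
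\newcommand{\bt}{\mathbf{t}}
\newcommand{\wh}{\widehat}

\begin{document}
\title{The Gao--Zhang height inequality beyond abelian varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Gao and Zhang conjectured that the Beilinson--Bloch height in a family of primitive homologically trivial cycles dominates a Weil height exactly off the Betti stratum. We prove this conjecture, in every codimension and over every base, when the cohomology of the fibers is generated by $H^1$ and $H^2$. This covers all cycles on products of curves and surfaces. For arbitrary families, we show that the weight--monodromy conjecture implies the Northcott property, and hence the positivity of the height at all but finitely many points of bounded degree off the Betti stratum.
\end{abstract}

\tableofcontents

\section{Introduction}

For a section of an abelian scheme over a curve, Silverman \cite{Si} and Tate \cite{Ta} compared the N\'eron--Tate heights of the specializations with a Weil height on the base. Over a base of higher dimension, the height inequality of Dimitrov--Gao--Habegger \cite{DGH} gives a lower bound when the section is non-degenerate; see also Yuan--Zhang \cite{YZ}.

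Beilinson \cite{Be} and Bloch \cite{Bl} proposed an extension of the N\'eron--Tate height to homologically trivial cycles of any codimension, and predicted its sign. In this paper we study how this height varies in families, and we confirm the predicted sign at parameters of large height.

\subsection{Heights of cycles in families}
Let $S$ be a quasi-projective variety over a number field $K\subset\Qbar\subset\C$, and let $\hW$ be the height attached to an immersion of $S$ in a projective space. Let $f\colon X\to S$ be smooth and projective of relative dimension $d$, and let $L$ be relatively ample. Let $Z$ be a family of homologically trivial cycles of codimension $n\le (d+1)/2$. We assume that $Z$ is \emph{primitive}: $L^{d+2-2n}\cdot Z_s=0$ in the rational Chow group of each geometric fiber. For $s\in S(\Qbar)$ put
\[
\hBB(s)=\frac{(-1)^n}{[K(s):\Q]}\,\langle Z_s,\,L^{d+1-2n}\cdot Z_s\rangle .
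\]
At finite places we use Beilinson's $\ell$-adic local index (\S\ref{ss:local}). Under the hypotheses of our theorems it is defined for every $s$. It agrees with the index given by integral models whenever the latter is defined.

The \emph{Betti stratum} $S^{\Betti}\subset S(\C)$ is the union of the analytic curves along which the normal function of $Z$ is locally constant in Betti coordinates. Gao and Zhang proved that it is Zariski closed, and gave a criterion for its complement $S^{\amp}$ to be non-empty \cite[Thms.~9.1 and 9.5]{GZ}, \cite{GZ2}.

\begin{conj}[{\cite[Conj.~9.3]{GZ}}]\label{conj}
There are $\epsilon,c>0$ such that
\begin{equation}\label{eq:main}
\hBB(s)\ge\epsilon\,\hW(s)-c
\end{equation}
for all $s\in S^{\amp}(\Qbar)$. No larger open subvariety of $S$ has this property.
\end{conj}

Gao and Zhang \cite{GZ} proved this for Gross--Schoen and Ceresa cycles. They express the height by an adelic line bundle built from the Poincar\'e bundle of the Jacobian. Dong \cite{Do} has shown that the geometric part of this bundle is nef, and Gu \cite{Gu} has constructed such bundles for generalized Ceresa cycles on abelian schemes. These constructions rest on Tate's limit argument, which needs an abelian variety.

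\subsection{Main results}
\begin{defn}
We say that $\BV=R^{2n-1}f_*\Q(n)$ is \emph{generated in degree $\le m$} if each $\ell$-adic realization $\BV_\ell$ is a direct summand of a finite sum of sheaves of weight $-1$ of the form $\big(\bigotimes_iR^{j_i}g_{i*}\Q_\ell\big)(a)$, where the $g_i$ are smooth and projective over $S$ and $j_i\le m$.
\end{defn}

This always holds with $m=2n-1$. It holds with $m=2$, for every $n$, if $X$ is a fiber product of families of curves, surfaces and abelian varieties, or is dominated by such a product. There is no restriction on the surfaces; their cohomology need not come from abelian varieties.

\begin{thm}\label{thm:A}
Conjecture~\ref{conj} holds if $\BV$ is generated in degree $\le2$.
\end{thm}

Write $\mathrm{WM}(m)$ for Deligne's weight--monodromy conjecture for smooth projective varieties of dimension $\le m$ over $p$-adic fields. It is the usual hypothesis under which the $\ell$-adic local index is defined. It is known for $m\le2$ \cite{RZ,dJ}.

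\begin{thm}\label{thm:B}
Assume that $\BV$ is generated in degree $\le m$ and that $\mathrm{WM}(m)$ holds. Then there are $\epsilon>0$ and a finite set $\Sigma$ of primes with the following property. For each $e\ge1$ there is $c$ such that \eqref{eq:main} holds for all $s\in S^{\amp}(\Qbar)$ for which $K(s)$ has ramification indices $\le e$ above $\Sigma$. No larger open subvariety of $S$ has this property.
\end{thm}

\begin{cor}
Assume that $\BV$ is generated in degree $\le2$, or that the family is arbitrary and $\mathrm{WM}(2n-1)$ holds. Then for all real $\delta$ and $H$ the set
\[
\{s\in S^{\amp}(\Qbar):\ [K(s):K]\le\delta,\ \hBB(s)\le H\}
\]
is finite. In particular $\hBB(s)>0$, as Beilinson and Bloch predict, for all but finitely many $s\in S^{\amp}(\Qbar)$ of degree $\le\delta$.
\end{cor}

\begin{remark}
Theorem~\ref{thm:A} is unconditional. For $m\ge3$, Theorem~\ref{thm:B} is conditional, and it falls short of Conjecture~\ref{conj} because $c$ depends on $e$. We do not prove that $\hBB(s)\ge0$ at every point, even for Gross--Schoen cycles.
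\end{remark}

\subsection{Sketch of proof}
We work one place at a time. On a normal crossing compactification of $S$, the monodromy of Hain's biextension defines a function $\mu$ of the orders of contact with the boundary. This function was studied by Brosnan--Pearlstein \cite{BP}. We show that the local height equals $\mu$ at almost all places, and is asymptotic to $\mu$ at the others. The Betti form then shows that the divisors approximating $\mu$ are big. This last step follows the strategy of \cite{GZ}.

At archimedean places the asymptotic belongs to the circle of results in \cite{Pe,KNU,BP}. We derive the form we need from a Harnack inequality.

The main work is at places of bad reduction. There the local height is a quotient of two determinants in several commuting monodromy operators, some geometric and some arithmetic. The denominator must be bounded below along sequences of parameters with many different rates of growth. We separate these rates using Deligne's splitting theorem. The use of this theorem for $\ell$-adic asymptotics is due to Kato \cite{Kato}, in connection with his work with Bloch on heights. Weight--monodromy, applied to the boundary as well as to the fibers, gives the bound when the arithmetic parameters have rational limits. This yields Theorem~\ref{thm:B}. Points of unbounded ramification also produce irrational limits. For curves and surfaces we treat these by showing that the determinants are monotone in the parameters, and we then pass to tensor products.

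\subsection{Organization of the paper}
In \S\ref{s:local} we define the local heights and $\mu$. Archimedean places are treated in \S\ref{s:arch}. The linear algebra is in \S\ref{s:limit}, and we apply it to bad places in \S\ref{s:bad}. The main theorems are proved in \S\ref{s:proof}.

\section{Local heights and monodromy}\label{s:local}
In this section we express the local heights through monodromy, and compute them at places of good reduction.

\subsection{The height of a monodromy operator}
Let $N$ be a nilpotent operator preserving a finite increasing filtration $W$. The \emph{relative monodromy filtration} $M=M(N,W)$ is characterized, when it exists, by
\[
NM_k\subset M_{k-2},\qquad N^k\colon\gr^M_{w+k}\gr^W_w\xrightarrow{\ \sim\ }\gr^M_{w-k}\gr^W_w\quad(k\ge0).
\]
A \emph{biextension space} is a finite-dimensional complex vector space $B=W_0$ with $\gr_0^W=\C$, $\gr^W_{-1}=V$, $W_{-2}=\C\eta$ and $W_{-3}=0$, where $\eta$ is a given non-zero vector.

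\begin{lemma}\label{lem:lambda}
Suppose that $M=M(N,W)$ exists on $B$. Then some lift $e$ of $1\in\gr^W_0$ satisfies $Ne=\lambda(N)\eta$ for a scalar $\lambda(N)$, and this scalar does not depend on $e$. The function $\lambda$ is continuous on the set of operators with a given $M$.
\end{lemma}
\begin{proof}
Take a lift in $M_0$. As $NM_0V=M_{-2}V$, we can correct it inside $M_0$ so that $Ne\in W_{-2}$. If $x\in W_{-1}$ and $Nx\in W_{-2}$, then $x\in M_{-1}$, because $\ker(N|V)\subset M_{-1}V$. Hence $Nx\in M_{-3}\cap W_{-2}=0$, which proves independence. Finally, $\lambda(N)$ is the quotient of the determinants of $N\colon\gr_0^M\to\gr_{-2}^M$ on $B$ and on $V$, and the second is non-zero.
\end{proof}

\subsection{Local heights}\label{ss:local}
For a prime $p$ take $\ell=3$, or $\ell=5$ if $p=3$. Fix generators of $\Z_\ell(1)$ and embeddings $\Q_\ell\to\C$, and extend scalars to $\C$. Let $F/\Q_p$ be finite, with uniformizer $\varpi$ and $|p|=1/p$. An $\ell$-adic representation $H$ of $G_F$ of geometric origin is graded by the weights of a lift of geometric Frobenius. Its monodromy operator $N$, which we multiply by $-\log|\varpi|$, has degree $-2$. We call $H$ \emph{pure of weight $w$} if $N^k\colon H_{w+k}\to H_{w-k}$ is bijective for all $k\ge0$. Purity of weight $w$ is stable under kernels, cokernels and extensions, and tensor products of pure representations are pure. The statement $\mathrm{WM}(m)$ is that $H^w$ of a smooth projective variety of dimension $\le m$ over $F$ is pure of weight $w$.

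Choose a cycle $Z'_s$ disjoint from $Z_s$ and rationally equivalent to $(-1)^nL^{d+1-2n}Z_s$. A subquotient $B_s$ of $H^{2n-1}(X_s\setminus|Z_s|,|Z_s'|)(n)$ has graded pieces $\Q$, $\BV_s$ and $\Q(1)$, in each realization. At an archimedean place $v$, let $\lambda_v(s)$ be the height of this mixed Hodge structure \cite{Ha90}. At a finite place, put
\[
\lambda_v(s)=\operatorname{Re}\lambda(N_s),
\]
where $N_s$ is the monodromy operator of $B_s$. Under our hypotheses $\BV_s$ is pure of weight $-1$, by the Lefschetz theorems. So the Frobenius weight filtration of $B_s$ is $M(N_s,W)$, and $\lambda(N_s)$ is defined. At every place the Kummer extension of $a$ has height $-\log|a|_v$.

With a suitable sign for the generator of $\Q(1)$, these are the local indices of $(Z_s,Z'_s)$; see \cite[\S2]{Be}, \cite{Ha90} and \cite{Sch}. In particular, if $Z_s$ has an extension to a regular model which is homologically trivial on the special fiber, then $\lambda(N_s)$ is the normalized intersection number on that model. The sum
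\[
\hBB(s)=\frac1{[K(s):\Q]}\sum_v[K(s)_v:\Q_v]\,\lambda_v(s)
\]
over the places of $K(s)$ does not depend on $Z'_s$.

\subsection{The boundary function}\label{ss:prep}
Let $S$ be geometrically irreducible. After extending $K$ and replacing $S$ by a finite \'etale cover of a dense open subset, we can arrange the following. We then call the family \emph{prepared}.
\begin{enumerate}
\item[(a)] The cycles $Z_s'$ form a family. The $B_s$ form an admissible variation of mixed Hodge structures $\BB$ at each complex place, and lisse $\ell$-adic sheaves on $S$.
\item[(b)] For $\ell=3,5$, a lattice in $\BB_\ell$ is constant modulo $\ell$. Thus the monodromy group is pro-$\ell$, and local monodromy is unipotent.
\item[(c)] $S=\bar S\setminus D$, where $\bar S$ is smooth, projective and geometrically connected, and $D=D_1+\dots+D_k$ has simple normal crossings. Each $D_I=\bigcap_{i\in I}D_i$ is empty or geometrically connected.
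\item[(d)] Each family $g_i$ that generates $\BV$ has relative dimension $j_i$. (Take linear sections.)
\end{enumerate}
We assume this until the end of \S\ref{ss:big}.

Let $t\in\R^k_{\ge0}$ have support $I$, with $D_I\ne\emptyset$. Let $N_i$, $i\in I$, be the logarithms of the local monodromy of $\BB$ at a general point of $D_I$. Put
\[
\mu(t)=\lambda\Big(\sum_{i\in I}t_iN_i\Big).
\]
The relative monodromy filtration exists and depends only on $I$ \cite{Kas}. So $\mu$ is homogeneous of degree one, continuous on each open face, and rational at rational points. It can be computed $\ell$-adically, so it does not depend on the complex place.

Choose non-negative Weil functions $t_{i,v}$ for the $D_i$, given by a model at almost all $v$. Put $\bt_v=(t_{1,v},\dots,t_{k,v})$ and $|t|=\sum t_i$.

\subsection{Places of good reduction}\label{ss:tame}
We recall a construction from \cite[1.7.8--1.7.10]{De}. Let $\CD=\bigcup\CD_j$ be a simple normal crossing divisor on a regular scheme $\CS$ on which $\ell$ is invertible. Let $\BH$ be lisse on $\CS\setminus\CD$, and tame and unipotent along $\CD$. Local equations $z_j$ of the $\CD_j$ determine a lisse sheaf $\BH[I]$ on each open stratum $\CD_I^\circ$, with commuting operators $N_j\colon\BH[I]\to\BH[I](-1)$ for $j\in I$. The construction is exact, transitive in $I$, and compatible with tensor products. The isomorphism class of a stalk with its operators is constant on each connected component of $\CD_I^\circ$. If a point $s$ over a $p$-adic field specializes to $x\in\CD_I^\circ$, then $\BH_s\simeq\BH[I]_x$, compatibly with the Frobenius weight filtrations, and
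\begin{equation}\label{eq:tame}
N_s=\sum_{j\in I}\tau_jN_j,\qquad\tau_j=-\log|z_j(s)|.
\end{equation}

\begin{prop}\label{prop:good}
There is a finite set $\Sigma$ of primes such that $\lambda_v=\mu(\bt_v)$ on $S(\bar K_v)$ for all finite places $v$ not above $\Sigma$.
\end{prop}
\begin{proof}
After inverting finitely many primes, $(\bar S,D)$ extends to a smooth projective scheme with a relative simple normal crossing divisor, and $\BB_3$ extends to a lisse sheaf on the complement. The strata are connected and meet the generic fiber. So the operators in \eqref{eq:tame} are those that define $\mu$.
\end{proof}

\section{Archimedean local heights}\label{s:arch}
The goal of this section is the following estimate, which holds for every prepared family.

\begin{prop}\label{prop:arch}
The function $\mu$ is continuous. Fix a continuous homogeneous extension of it to $\R_{\ge0}^k$. For each archimedean place $v$ and each $\epsilon>0$, there is $C$ such that
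\begin{equation}\label{eq:est}
|\lambda_v-\mu(\bt_v)|\le\epsilon|\bt_v|+C
\end{equation}
on $S(\bar K_v)$.
\end{prop}

We use two known facts. First, $\lambda_v$ is smooth, and its curvature form is the semi-positive Betti form $\beta$ \cite[Thm.~13.1]{Ha13}, \cite[\S2.5]{GZ}. Explicitly, on a disc with coordinate $q$, lift the normal function to a map $\xi$ into the real primitive cohomology. Then $\sigma=\partial_q\xi$ has Hodge type $(-1,0)$, and $\partial_q\partial_{\bar q}\lambda_v$ is a fixed positive multiple of the squared Hodge norm of $\sigma$.

Second, let $\gamma$ be a holomorphic arc in $\bar S$ that meets $D$ only at $q=0$, with orders of contact $t$. By a theorem of Lear and Pearlstein \cite[\S5]{Pe},
\begin{equation}\label{eq:lear}
\lambda_v(\gamma(q))=-\mu(t)\log|q|+O(1).
\end{equation}

\subsection{A Harnack inequality}
Take a relatively compact coordinate polydisc centered at a point of $D$. It meets $S$ in $P=(\Delta^*)^r\times\Delta^{\dim S-r}$, with coordinates $z_j=e^{-y_j+\sqrt{-1}x_j}$ and $w$. Put $\mu_j=\lambda(N_j)$. By \eqref{eq:lear}, the function $\lambda_v-\sum\mu_jy_j$ is bounded and subharmonic in each $z_j$ separately. The maximum principle, applied to one variable after another, shows that it is bounded above on $P$. So for a suitable constant $C_0$ the function
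\[
u=C_0+\sum\mu_jy_j-\lambda_v
\]
is positive and plurisuperharmonic on $P$.

\begin{lemma}\label{lem:harnack}
There is $C$ such that $|\nabla\log(u\circ\phi)(0)|\le C$ for every holomorphic map $\phi\colon\Delta\to P$.
\end{lemma}
\begin{proof}
Pull everything back by $\phi$. All constants below are independent of $\phi$. Period maps decrease distances \cite{GS}. Hence on $\Delta_{3/4}$ the Higgs field $\theta$ is bounded, and the Hodge norms are uniformly comparable to the one at $0$.

The vector $\partial_{\bar q}\sigma=\partial_q\bar\sigma$ is real and lies in $F^{-1}$. So it has components only of types $(-1,0)$ and $(0,-1)$. The first is $\theta(\bar\sigma)$, and the second is its conjugate. Thus $\|\partial_{\bar q}\sigma\|\le C\|\sigma\|$. The interior estimate for $\bar\partial$ gives
\[
\sup_{\Delta_{1/4}}\|\sigma\|^2\le C\int_{\Delta_{1/2}}\|\sigma\|^2\le C'u(0).
\]
The last inequality follows from the Riesz decomposition of the positive superharmonic function $u$.

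Therefore the Laplacian of $u$ is $O(u(0))$ on $\Delta_{1/4}$. Its Newton potential has $C^1$-norm $O(u(0))$. Subtracting it from $u$ leaves a harmonic function bounded below by $-O(u(0))$. The classical Harnack inequality now gives $|\nabla u(0)|=O(u(0))$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:arch}}
Let $\bar u(y)$ be the mean of $u$ over the angles $x$, at $w=0$. It is positive and concave. By Lemma~\ref{lem:harnack}, $|\partial_{x_j}\log u|\le C/y_j$, and the derivatives of $\log u$ in $w$ are bounded near $w=0$. Hence $u/\bar u(y)$ tends to $1$ at the center of the polydisc. It is bounded where $w=0$ and all $y_j\ge1$.

Put $\mathbf 1=(1,\dots,1)$. As $\rho\to\infty$, the functions $(\bar u(\mathbf 1+\rho t)-\bar u(\mathbf 1))/\rho$ decrease to a non-negative function $u_\infty(t)$ on $\R^r_{\ge0}$. This function is concave and upper semicontinuous. A finite concave function on a polyhedron is also lower semicontinuous \cite[Thm.~10.2]{Ro}. So $u_\infty$ is continuous, and by Dini's theorem the convergence is uniform on the unit simplex. Consequently $u=u_\infty(y)+o(|y|)$ at the center of the polydisc.

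For $t\in\Z^r_{\ge0}\setminus\{0\}$, apply \eqref{eq:lear} to the arcs $z_j=e^{-1+\sqrt{-1}x_j}q^{t_j}$, $w=0$. Averaging over $x$, dominated convergence gives
\[
u_\infty(t)=\sum\mu_jt_j-\mu(t).
\]
Since $\mu$ is homogeneous and continuous on each open face, this holds on all of $\R^r_{\ge0}$. So $\mu$ is continuous, and $\lambda_v=\mu(y)+o(|y|)$ at the center. The compactness of $\bar S(\C)$ gives \eqref{eq:est}. \qed

\section{A limit formula for commuting monodromy operators}\label{s:limit}
In this section we study $\lambda(\sum t_jN_j)$ when the $t_j$ have different orders of magnitude. We use only linear algebra.

\subsection{Monodromy systems}
\begin{defn}
A \emph{monodromy system} consists of a finite-dimensional complex vector space $H$, commuting operators $N_j$ indexed by a finite set $J$, filtrations $M^I$ for $I\subset J$, and a grading $Y$ of $M^J$, subject to these conditions.
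\begin{enumerate}
\item[(i)] $Y$ and the $N_j$ preserve every $M^I$, and $[Y,N_j]=-2N_j$. If $j\in I$, then $N_jM^I_k\subset M^I_{k-2}$.
\item[(ii)] For $I\subset I'$ and positive rational numbers $c_j$,
\begin{equation}\label{eq:rel}
M^{I'}=M\Big(\sum_{j\in I'\setminus I}c_jN_j,\ M^I\Big).
\end{equation}
\end{enumerate}
We put $W=M^\emptyset$ and $N(t)=\sum t_jN_j$. The system is \emph{pure} of weight $w$ if $H=\gr^W_wH$.
\end{defn}

Fix an ordered partition $J=J_1\sqcup\dots\sqcup J_r$. Put $M^a=M^{J_1\cup\dots\cup J_a}$ for $0\le a\le r$, and $N^{(a)}(c)=\sum_{j\in J_a}c_jN_j$ for $c\in\R^J_{>0}$. Call an operator $N$ \emph{Lefschetz} for a grading if it has degree $-2$ and $N^k$ maps degree $k$ bijectively to degree $-k$ for all $k\ge0$.

\begin{thm}[Deligne; see \cite{Sw} and {\cite[\S2]{Kato}}]\label{thm:deligne}
There are commuting gradings $Y^0,\dots,Y^r=Y$ of $M^0,\dots,M^r$, functorial and compatible with tensor products, with the following property. The component of $N^{(a)}(\mathbf 1)$ of degree $0$ for $Y^0,\dots,Y^{a-1}$ and of degree $-2$ for $Y^a,\dots,Y^r$ is Lefschetz for $Y^a-Y^{a-1}$.
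\end{thm}

The cited theorem has one further hypothesis: the equality $M^a=M(N^{(a)}(\mathbf 1),M^{a-1})$ must persist on each $U=M^b_k$ with $b<a-1$. Here this is automatic. By \cite[Thm.~3.2.9]{Kas}, the filtration induced by $M^b$ on $\gr^{M^{a-1}}H$ has a canonical splitting, so $\gr^{M^{a-1}}U$ has a complement stable under all $N_j$. The shifted monodromy filtration on $\gr^{M^{a-1}}U$ is therefore the restriction of the one on $\gr^{M^{a-1}}H$, and so contains the filtration induced by $M^a|_U$. These two filtrations have the same total weight $\sum_i i\dim\gr_i$. Indeed, by \eqref{eq:rel}, both $M^a|_U$ and $M^{a-1}|_U$ have the total weight of $M^b|_U$. Hence they are equal.

\subsection{Regular shapes}
A sequence of points $t\in\R^J_{>0}$ has \emph{shape} $c$, for the given partition, if there are sequences $y_1,\dots,y_r>0$ with
\[
t_j/y_a\to c_j\quad(j\in J_a),\qquad y_a/y_{a+1}\to\infty\quad(a<r).
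\]
Every sequence has a subsequence with a shape, for some partition. Put $y_{r+1}=1$ and $g=\prod_{a=1}^r(y_a/y_{a+1})^{Y^a/2}$.

Let $\wh N^{(a)}(c)$ be the component of $N^{(a)}(c)$ of degree $0$ for $Y^1,\dots,Y^{a-1}$ and of degree $-2$ for $Y^a,\dots,Y^r$. For $j\in J_a$, all components of $N_j$ have degrees at most these, and have degree exactly $-2$ for $Y^r$. Hence
\begin{equation}\label{eq:conv}
g\,N^{(a)}(t)\,g^{-1}\to\wh N^{(a)}(c),\qquad g\,N(t)\,g^{-1}\to\wh N(c):=\sum_a\wh N^{(a)}(c).
\end{equation}
In particular the $\wh N^{(a)}(c)$ commute.

Now let $H$ be pure of weight $w$. We call the shape $c$ \emph{regular} for $H$ if $\wh N(c)$ is Lefschetz for $Y-w$. By Theorem~\ref{thm:deligne}, regularity passes to tensor products, direct sums and direct summands. Choose bases of the eigenspaces $H_i$ of $Y$, and put
\[
P_k(t)=\det\big(N(t)^k\colon H_{w+k}\to H_{w-k}\big).
\]

\begin{lemma}\label{lem:regular}
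Let $H$ be pure.
\begin{enumerate}
\item[(i)] If $M^a=M(N^{(a)}(c),M^{a-1})$, then $\wh N^{(a)}(c)$ is Lefschetz for $Y^a-Y^{a-1}$. If this equality holds for all $a$, then $c$ is regular.
\item[(ii)] If each $|P_k|$ is non-decreasing in each variable on $\R^J_{>0}$, then every shape is regular.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) Put $T=Y^a-Y^{a-1}$. Let $N'$ be the component of $N^{(a)}(c)$ of bidegree $(0,-2)$ for $(Y^{a-1},Y^a)$. By hypothesis, $N'^k$ maps the eigenspace $\{T=k\}$ bijectively to $\{T=-k\}$. Grade both by the $Y^b$ with $b<a$ and the $Y^b-T$ with $b\ge a$. The map is block triangular, with diagonal part $\wh N^{(a)}(c)^k$. The diagonal blocks are square by Theorem~\ref{thm:deligne}, so they are invertible.

If this holds for all $a$, we obtain commuting $\mathfrak{sl}_2$-triples. Their sum shows that $\wh N(c)$ is Lefschetz for $Y^r-Y^0=Y-w$.

(ii) Take a sequence $t$ of shape $c$, and let $t'_j=y_a$ for $j\in J_a$. The shape $\mathbf 1$ is regular by (i). So \eqref{eq:conv} gives
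\[
\frac{P_k(t)}{P_k(t')}\longrightarrow\frac{\det(\wh N(c)^k\colon H_{w+k}\to H_{w-k})}{\det(\wh N(\mathbf 1)^k\colon H_{w+k}\to H_{w-k})}.
\]
Eventually $t\ge\kappa t'$ for a fixed $\kappa>0$. Since $|P_k|$ is monotone and homogeneous, the limit is non-zero.
\end{proof}

\subsection{The limit formula}
\begin{prop}\label{prop:limit}
Let $B$ be a biextension space and a monodromy system, and suppose that the induced data on $V$ form a monodromy system. Let $t$ be a sequence whose shape $c$ is regular for $V$. Then $\lambda(N(t))$ is eventually defined, and $\lambda(N(t))/y_1$ converges. If moreover $M^1=M(N^{(1)}(c),W)$, then the limit is $\lambda(N^{(1)}(c))$.
\end{prop}
\begin{proof}
The operator $g$ preserves all $M^a$. It acts by $1$ on $\gr^W_0$ and by $y_1^{-1}$ on $\eta$. By regularity, $M^r$ is the relative monodromy filtration of $\wh N(c)$, hence eventually of $gN(t)g^{-1}$ and of $N(t)$. So Lemma~\ref{lem:lambda} gives
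\[
\lambda(N(t))/y_1=\lambda(gN(t)g^{-1})\longrightarrow\lambda(\wh N(c)).
\]

Make the last assumption, and omit $c$ from the notation. By Lemma~\ref{lem:regular}(i) applied to $V$, we have $M^1=M(\wh N^{(1)},W)$. The operators $y_1gN^{(1)}g^{-1}$ have the same relative monodromy filtration and tend to $\wh N^{(1)}$. Hence $\lambda(\wh N^{(1)})=\lambda(N^{(1)})$.

Choose a lift $e$ of $1$, of degree $0$ for $Y^1$, with $\wh N^{(1)}e=\lambda(N^{(1)})\eta$. For $a\ge2$, the vector $\wh N^{(a)}e$ lies in $W_{-1}$, has degree $0$ for $Y^1$, and is killed by $\wh N^{(1)}$. But $\wh N^{(1)}$ is injective on this part of $W_{-1}$. So $\wh N^{(a)}e=0$, and $\wh Ne=\lambda(N^{(1)})\eta$.
\end{proof}

\section{Local heights at places of bad reduction}\label{s:bad}
In this section $\BV$ is generated in degree $\le m$, and we assume $\mathrm{WM}(m)$. We fix a place $v$ above a prime $p$ and prove the following.

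\begin{prop}\label{prop:bad}
There is a dense open subset $U\subset S_{K_v}$ with the following property. For all $\epsilon>0$ and $e\ge1$ there is $C$ such that \eqref{eq:est} holds at all points of $U(\bar K_v)$ of ramification index $\le e$. If $m\le2$, then $C$ can be chosen independently of $e$.
\end{prop}

\subsection{Models and filtrations}\label{ss:models}
By \cite{dJ} there is a regular projective flat $\mathcal O_{K_v}$-scheme $\CS$ whose generic fiber is an alteration of $\bar S_{K_v}$, with a simple normal crossing divisor $\CD$ containing the special fiber and the preimage of $D$.

If $m\le2$ we ask for more. By \cite[Thm.~3.5]{IT} we can choose $(\CS,\CD)$ so that each generating family $g_i$ has an alteration which extends to a projective log smooth morphism $\CY\to\CS$. Here the log structure of $\CY$ is given by the preimage of $\CD$. After a log blow-up of $\CS$, which we may take regular, the morphism becomes saturated on extracting roots of local equations of $\CD$ \cite[\S A.4]{IKN}. Extracting these roots only rescales the operators $N_j$, so we do it freely near any given point. The cohomology of $g_i$ is a direct summand of that of $\CY$. The latter is tame and unipotent along $\CD$ once $\CY$ is saturated.

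Fix a closed point $x\in\CS$, and let $J$ index the components of $\CD$ through $x$. Call $I\subset J$ \emph{horizontal} if it contains no component of the special fiber. Let $\BH$ be $\BB_\ell$, $\BV_\ell$, or the cohomology of one of the families $\CY$. Let $H=\BH[J]_x$, with its filtration $W$ and the grading $Y$ by Frobenius weights.

\begin{lemma}\label{lem:system}
The filtrations $M^I=M(\sum_{j\in I}N_j,W)$ exist and make $H$ a monodromy system. If $I'$ is horizontal, then \eqref{eq:rel} holds for all positive real $c_j$.
\end{lemma}
\begin{proof}
For horizontal sets, embed $\bar K_v$ in $\C$. All the assertions are then Kashiwara's results on admissible variations \cite[\S\S4--5]{Kas}.

Suppose that $I$ is not horizontal. Each closed point of $\CD_I^\circ$ is the specialization of a $p$-adic point of $\CS\setminus\CD$, with any prescribed positive rational ratios between the orders of contact. At that point $\gr^W\BH$ is pure, by $\mathrm{WM}(m)$. So \eqref{eq:tame} shows that $M^I$ exists and is the Frobenius weight filtration at every closed point of $\CD^\circ_I$. In particular, $Y$ grades $M^J$, each $N_j$ with $j\in I$ lowers $M^I$ by two, and $\gr^{M^I}_a\BH[I]$ is pointwise pure of weight $a$. By uniqueness, $M^I$ is preserved by Frobenius and by all $N_j$. Deligne's theorem in characteristic $p$ \cite[1.8.4--1.8.5]{De}, applied to curves in $\CD_I$, now gives \eqref{eq:rel} for all $I'\supset I$.

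It remains to treat the case where $I$ is horizontal and $I'$ is not. We may assume $I\neq\emptyset$. Choose a point $s\in\CD_I^\circ(F)$, with $F$ a $p$-adic field, that specializes to $\CD^\circ_{I'}$ with orders of contact proportional to the $c_j$. As $M^{I'}$ is the Frobenius weight filtration, it suffices to show that the representation $\gr_a^{M^I}\BH[I]_s$ of $G_F$ is pure of weight $a$.

Restrict to an arc $\operatorname{Spec}F[[q]]\to\CS$ through $s$, transverse to the $\CD_j$ with $j\in I$. After replacing $F$ by a finite extension and $q$ by a root, a smooth projective variety of dimension $\le m$ over $F((q))$ has strictly semistable reduction. Its weight spectral sequence is $G_F$-equivariant, degenerates at $E_2$, and abuts to the monodromy filtration \cite{St,GN,RZ}. Each row of $E_1$ consists of Tate twists of cohomology groups of smooth projective $F$-varieties of dimension $\le m$. By $\mathrm{WM}(m)$, the terms in a row are pure of the same weight. Hence so are the terms of $E_2$. This purity passes to tensor products and direct summands, hence to $\BV_\ell$. It passes to $\BB_\ell$ by extensions.
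\end{proof}

\subsection{Curves and surfaces}
\begin{lemma}\label{lem:monotone}
Let $\BH$ be the middle cohomology of a saturated family $\CY\to\CS$ as above, of relative dimension $w\le2$. Then each $|P_k|$ is non-decreasing in each variable on $\R^J_{>0}$.
\end{lemma}
\begin{proof}
The geometric fiber $\CY_x$ is stratified by its log structure. Each stratum has a cone $\sigma$ with a linear map to $\R^J_{\ge0}$. This map is surjective, since a saturated morphism is exact. For $t\in\R^J_{>0}$ its fiber $\sigma_t$ is a polytope, whose dimension is the codimension of the stratum. These polytopes form a complex $\Delta_t$, whose combinatorial type $\Delta$ does not depend on $t$. If $t'\ge t$, then $\sigma_{t'}$ contains the translate of $\sigma_t$ by a point of $\sigma$ above $t'-t$. So the lattice volume $\vol(\sigma_t)$ is non-decreasing in $t$.

By continuity and homogeneity, it suffices to compare the values of $P_k$ at points $t$ with sufficiently divisible integer coordinates. Pull $\CY$ back to a trait through $x$ with orders of contact $t$. After a further ramified extension, a unimodular triangulation of $\Delta_t$ gives a strictly semistable model of the generic fiber \cite{KKMS}, \cite[\S1]{Sa}. We use its weight spectral sequence \cite{RZ}, in which the monodromy is induced by identity maps between the cohomology groups of the strata.

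The space $\gr_{2w}H$ is the space of top-dimensional cycles of the triangulation. Such a cycle $a$ has one coefficient $a_\sigma$ on each $w$-cell $\sigma$ of $\Delta$, and this cell contains $w!\vol(\sigma_t)$ simplices. So the Poincar\'e pairing satisfies
\begin{equation}\label{eq:top}
\langle N(t)^wa,a'\rangle=\pm\,w!\sum_\sigma\vol(\sigma_t)\,a_\sigma a'_\sigma .
\end{equation}

Let $w=2$. An edge $\sigma$ of $\Delta$ corresponds to a smooth projective curve $C_\sigma$ in $\CY_x$. It gives $\vol(\sigma_t)$ double curves isomorphic to $C_\sigma$, joined by ruled surfaces. All other double curves are rational. The space $\gr_3H$ is the kernel of the Gysin map on $H^1$ of the double curves. The ruled surfaces force an element $a$ of this kernel to have the same component $a_\sigma\in H^1(C_\sigma)(-1)$ on all copies of $C_\sigma$. The remaining conditions cut out the rational Tate module of an abelian subvariety $A\subset\prod\operatorname{Jac}(C_\sigma)$. Namely, $A$ is the connected kernel of the signed map to the Albanese varieties of the desingularized components of $\CY_x$. It does not depend on $t$, and
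\begin{equation}\label{eq:mid}
\langle N(t)a,a'\rangle=\pm\sum_\sigma\vol(\sigma_t)\,\langle a_\sigma,a'_\sigma\rangle_{C_\sigma}.
\end{equation}

The coordinates $a_\sigma$ do not depend on the trait or on the triangulation. To see this, resolve the constant sheaf on $\CY_x$ by the constant sheaves of its closed strata. This gives a class in $\gr_0H^w(\CY_x)$ for each $w$-cell and, when $w=2$, a map $H^1(C_\sigma)\to\gr_1H^2(\CY_x)$ for each edge. The $a_\sigma$ are obtained by pairing $a$ with their images under the specialization map $H^w(\CY_x)\to H$, which does not involve the trait.

Up to a constant factor, $P_w(t)$ is therefore the determinant of the real semi-positive form \eqref{eq:top} on $H_w(\Delta,\R)$. For $w=2$, \eqref{eq:mid} shows that $P_1(t)$ is a constant multiple of the square of the top self-intersection of $\sum\vol(\sigma_t)\Theta_\sigma$ on $A$. Here $\Theta_\sigma$ is the pullback of the theta class, which is nef. Both quantities are non-decreasing in the volumes.
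\end{proof}

\begin{cor}\label{cor:regular}
If $m\le2$, then every shape is regular for $V=\BV_\ell[J]_x$.
\end{cor}
\begin{proof}
Apply Lemmas~\ref{lem:monotone} and~\ref{lem:regular}(ii) to the families $\CY$. Then pass to tensor products, sums and direct summands.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:bad}}
Let $U$ be a dense open subset over which the alteration is finite and whose preimage avoids $\CD$. Suppose that the proposition fails. Then there is a sequence of points $s\in U(\bar K_v)$, of bounded ramification if $m>2$, along which
\begin{equation}\label{eq:contra}
|\lambda_v(s)-\mu(\bt_v(s))|-\epsilon|\bt_v(s)|\longrightarrow+\infty .
\end{equation}
Lift these points to $\CS$. This multiplies their ramification indices by a bounded amount. Passing to a subsequence, we may assume that all of them specialize to one connected component of a stratum $\CD_J^\circ$. Fix a closed point $x$ of this component. By \S\ref{ss:tame}, we have $\lambda_v(s)=\operatorname{Re}\lambda(N(\tau))$ on the single space $B=\BB_\ell[J]_x$, where $\tau_j=-\log|z_j(s)|$.

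The vertical $\tau_j$ are bounded, and their maximum is bounded away from zero. For horizontal $j$, let $\alpha_{ij}$ be the multiplicity of $\CD_j$ in the pullback of $D_i$. For vertical $j$, put $\alpha_{ij}=0$. Then $\bt_v(s)=\alpha\tau+O(1)$. If $j$ is horizontal and all $\alpha_{ij}$ vanish, then $N_j=0$ on $B$; in this case we replace $\tau_j$ by $\log p$. Now $\max_j\tau_j$ is comparable to $1+|\bt_v(s)|$. Pass to a subsequence along which $\tau$ has a shape $c$, and each $\tau_j$ is bounded or tends to infinity.

We claim that $c$ is regular for $V$. If $m\le2$, this is Corollary~\ref{cor:regular}. Otherwise the $\tau_j$ lie in a fixed discrete subgroup of $\R$. We may then assume that the bounded ones are constant. They form the last block $J_r$, which contains all vertical indices, and we can choose $y_r$ so that $c$ is rational on $J_r$. The earlier blocks are horizontal. So Lemma~\ref{lem:system} verifies the hypothesis of Lemma~\ref{lem:regular}(i) for every $a$, and the claim follows.

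By Proposition~\ref{prop:limit}, $\lambda_v(s)/y_1$ converges. If $y_1$ is bounded, this contradicts \eqref{eq:contra}. Otherwise $y_1\to\infty$ and $J_1$ is horizontal. Let $c'$ agree with $c$ on $J_1$ and vanish elsewhere. Lemma~\ref{lem:system} and Proposition~\ref{prop:limit} give
\[
\lambda_v(s)/y_1\longrightarrow\lambda(N(c'))=\mu(\alpha c'),
\]
where the equality is the functoriality of local monodromy in characteristic zero. On the other hand $\bt_v(s)/y_1\to\alpha c'\neq0$, and $\mu$ is continuous. This again contradicts \eqref{eq:contra}. \qed

\section{Proof of the main theorems}\label{s:proof}

\subsection{Approximating divisors and bigness}\label{ss:big}
We keep a prepared family, with $b=\dim S\ge1$. Let $\epsilon\in(0,1)$ be rational. By the Stone--Weierstrass theorem for lattices, there is a difference $\psi$ of two maxima of rational linear forms such that $|\mu(t)-\psi(t)|\le\epsilon|t|$ on $\R^k_{\ge0}$. Principalize the corresponding monomial ideals on a smooth modification $\tilde S\to\bar S$ which is an isomorphism over $S$. Then
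\[
g^\pm_v=\psi(\bt_v)\pm2\epsilon|\bt_v|
\]
are Weil functions of $\Q$-divisors $E^\pm_\epsilon$ on $\tilde S$. We omit pullbacks to $\tilde S$ from the notation, so that $E^+_\epsilon-E^-_\epsilon=4\epsilon D$.

Fix an integer $\kappa\ge3+\max_{|t|=1}|\mu(t)|$, and a very ample divisor $A$ on $\bar S$ with $A-\kappa D$ effective. Then $A-D$ and $A-E^+_\epsilon$ are effective for every $\epsilon$. The next lemma holds for every prepared family over $\C$.

\begin{lemma}\label{lem:big}
If $\beta^b\not\equiv0$, then $E^-_\epsilon-\epsilon A$ is big for all small $\epsilon$. Conversely, if some $E^-_\epsilon$ is big, then $\beta^b\not\equiv0$.
\end{lemma}
\begin{proof}
Let $v$ be the given complex place. By Proposition~\ref{prop:arch}, we have $g_v^--C\le\lambda_v\le g^+_v+C$. So $\lambda_v$ defines a singular semi-positive metric on $E^+_\epsilon$, with curvature $\beta$ on $S$. Boucksom's theorem \cite[Thm.~1.2]{Bo} gives $\vol(E^+_\epsilon)\ge\int_S\beta^b$.

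For rational $\delta>0$ and sufficiently divisible $q$, restrict the sections of $qE_\epsilon^+$ to $q\delta$ general members $A'$ of $|A|$. Since $A-E_\epsilon^+$ is effective, vanishing on each $A'$ imposes at most $h^0(A',qA)$ conditions. Therefore
\[
\vol(E_\epsilon^+-\delta A)\ge\vol(E_\epsilon^+)-b\,\delta\,(A^b).
\]
Taking $\delta=5\epsilon$, we get $\vol(E^-_\epsilon-\epsilon A)\ge\int_S\beta^b-5b\epsilon(A^b)$. This proves the first assertion.

If $E^-_\epsilon$ is big, it has a semi-positive metric of positive non-pluripolar mass. On $S$ this metric is given by a function $\phi\le g_v^-+C\le\lambda_v+C'$. So $\phi$ defines a semi-positive metric on $E^+_\epsilon$ which is at least as singular as $\lambda_v$. By the monotonicity of non-pluripolar masses \cite[Thm.~1.2]{WN}, we have $\int_S\beta^b>0$.
\end{proof}

Now assume the hypotheses of Theorem~\ref{thm:B}. Sum Propositions~\ref{prop:good}, \ref{prop:arch} and~\ref{prop:bad} over all places. The algebraic points excluded by Proposition~\ref{prop:bad}, together with their conjugates, are not Zariski dense. So on a dense open subset of $S$ we obtain
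\begin{equation}\label{eq:sandwich}
h_{E^-_\epsilon}(s)-C\le\hBB(s)\le h_{E^+_\epsilon}(s)+C.
\end{equation}
Here $C$ depends on $\epsilon$. If $m>2$, it also depends on a bound $e$ for the ramification above $\Sigma$. The same convention applies to the constants $c$ below.

\begin{prop}\label{prop:generic}
An inequality $\hBB\ge\epsilon_0h_A-c$ with $\epsilon_0>0$ holds on a dense open subset of $S$ if and only if $\beta^b\not\equiv0$.
\end{prop}
\begin{proof}
If $\beta^b\not\equiv0$, choose $\epsilon$ so that $E^-_\epsilon-\epsilon A$ is big. Its height is bounded below outside a divisor, and we conclude by \eqref{eq:sandwich}.

Conversely, suppose that the inequality holds. By \eqref{eq:sandwich}, the height of $E^+_\epsilon-\epsilon_0A$ is bounded below at the points of bounded degree in a dense open subset. So this divisor has non-negative degree on every curve that meets the subset, and it is pseudo-effective by \cite{BDPP}. For $4\epsilon<\epsilon_0$ it follows that $E^-_\epsilon$ is big. Now apply Lemma~\ref{lem:big}.
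\end{proof}

\subsection{Proof of Theorems~\ref{thm:A} and~\ref{thm:B}}
We return to the family of the introduction. Call an irreducible subvariety $T\subset S_\C$ of positive dimension \emph{degenerate} if $\beta^{\dim T}$ vanishes on its smooth locus. By \cite[\S2.5 and Thm.~9.1]{GZ}, every degenerate subvariety lies in $S^{\Betti}$, and every irreducible component of $S^{\Betti}$ is degenerate.

Preparing the family over $T$ does not affect degeneracy. By Lemma~\ref{lem:big}, degeneracy depends only on the compactification and on $\mu$. These data are algebraic, so degeneracy is invariant under $\operatorname{Aut}(\C/K)$. As in \cite[\S8.2]{GZ}, it follows that $S^{\Betti}$ is defined over $K$.

We prove \eqref{eq:main} on $T\cap S^{\amp}$, for each irreducible closed $T\subset S_{\Qbar}$, by induction on $\dim T$. There is nothing to prove if $T$ is a point or lies in $S^{\Betti}$. Otherwise $T$ is not degenerate. Apply Proposition~\ref{prop:generic} to a preparation of the family over $T$. Lifting points to it multiplies ramification indices by a bounded amount, and $h_A$ dominates a positive multiple of $\hW$, up to a constant, on a dense open subset. So \eqref{eq:main} holds on a dense open subset of $T$. The induction hypothesis applies to the finitely many components of the complement. We take the least $\epsilon$ and the union of the sets $\Sigma$ that occur; neither depends on $e$. If $m\le2$, then $\mathrm{WM}(m)$ is known, and $c$ does not depend on $e$ either.

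Finally, suppose that the inequality holds on an open subvariety that meets a component $T$ of $S^{\Betti}$. On a preparation of the family over $T$, the height $\hW$ dominates a positive multiple of $h_A$, up to a constant, on a dense open subset. Proposition~\ref{prop:generic} then shows that $T$ is not degenerate, which is a contradiction. \qed

\end{document}
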